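\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{teoalpha}{Theorem}
\renewcommand{\theteoalpha}{\Alph{teoalpha}}
\newtheorem{coralpha}[teoalpha]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\oT}{\overline{\mathcal T}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\pr}{pr}

\title{Roitman's theorem for one-cycles on abelian varieties over $\overline{\mathbb F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

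\begin{abstract}
By Roitman's theorem, the Bloch map is an isomorphism on torsion zero-cycles. We prove that it is also an isomorphism on torsion one-cycles, for every abelian variety over the algebraic closure of a finite field and at every prime $\ell$ other than the characteristic $p$. This determines the Chow group of one-cycles, and the corresponding Griffiths group, after inverting $p$. The result is unconditional. Its main step is to lift torsion one-cycles along isogenies.
\end{abstract}

\maketitle

Let $V$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$. Bloch \cite{Bloch} constructed homomorphisms
$$\lambda^i:\CH^i(V)[\ell^\infty]\longrightarrow H^{2i-1}(V,\Q_\ell/\Z_\ell(i))$$
that commute with the action of correspondences. They are an algebraic form of the Abel--Jacobi map on torsion cycles, and the following is known about them in general.

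\begin{teoalpha}[Roitman \cite{Roitman}, Bloch \cite{Bloch}, Merkurjev--Suslin \cite{MS}; see also \cite{CTSS}]\label{T:known}
The map $\lambda^i$ is bijective for $i=1$ and for $i=d$, and it is injective for $i=2$.
\end{teoalpha}

For one-cycles, that is, for $i=d-1$, both surjectivity and injectivity fail over $\mathbb C$, even for abelian varieties. If $A$ is a very general principally polarized abelian threefold, then $\lambda^2$ is not surjective and $\CH_1(A)/\ell$ is infinite. The product of $A$ with a very general elliptic curve has infinitely many classes of one-cycles of order $\ell$. We refer to Totaro \cite{Totaro}, who builds on Bloch--Esnault \cite{BE} and Schoen \cite{Schoen00}.

Over $\overline\F_p$ the problem has a different character. By Soul\'e \cite{Soule} (see also K\"unnemann \cite{Kunnemann}), numerically trivial one-cycles on an abelian variety over $\overline\F_p$ are torsion. To compute the Chow group of one-cycles is therefore to compute its torsion subgroup. Schoen studied the Abel--Jacobi map of the cube of the Fermat cubic curve in \cite{Schoen95}. In \cite{Schoen99} he deduced surjectivity results for one-cycles on general varieties from the Tate conjecture for surfaces. For threefolds, the problem is closely tied to a question of Colliot-Th\'el\`ene and Kahn on unramified cohomology in degree three \cite[Question~5.4]{CTK}. Scavia and Suzuki \cite{SS} recently proved a vanishing theorem for that group on the cube of the Fermat cubic curve, together with further results that assume the Tate conjecture for surfaces.

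\medskip

Our main result settles the problem, away from $p$, for abelian varieties of every dimension.

\begin{teoalpha}[Roitman's theorem for one-cycles]\label{T:main}
Let $X$ be an abelian variety of dimension $g$ over $\overline\F_p$. For every prime $\ell\ne p$, the Bloch map
$$\lambda^{g-1}:\CH_1(X)[\ell^\infty]\longrightarrow H^{2g-3}(X,\Q_\ell/\Z_\ell(g-1))$$
is an isomorphism.
\end{teoalpha}

The theorem is proved in \S\ref{SS:main}. We make no claim about $p$-primary torsion, or about arbitrary smooth projective varieties.

The new cycles in the proof are divisors on surfaces $(Z\times Z)/G$, where $Z\to C$ is an \'etale abelian cover of curves induced by an isogeny. We find them on special members of a family, by combining a monodromy computation with the Chebotarev density theorem. This strategy is due to Schoen \cite{Schoen98,Schoen99}, who applies it to Lefschetz pencils of surfaces and then needs the Tate conjecture. On our surfaces the relevant classes are polynomials in the Frobenius endomorphism of $Z$, so they are algebraic by construction (\S\ref{S:divisors}). They yield the surjectivity of the Bloch map in \S\ref{S:image}. In \S\ref{S:lifting} they are used to lift torsion one-cycles along isogenies, and hence to show that $\CH_1(X)[\ell^\infty]$ is divisible. Injectivity then follows from the Fourier transform, Theorem~\ref{T:known}, and a criterion of Achter, Casalaina-Martin and Vial \cite{ACMV} for a kernel to be divisible.

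\medskip

We give two applications, both proved in \S\ref{S:applications}. The first describes the Chow group.

\begin{coralpha}[The Chow group of one-cycles]\label{C:Chow}
Let $X$ be an abelian variety over $\overline\F_p$ of dimension $g$ and Picard number $\varrho$. Then
$$\CH_1(X)[1/p]\simeq \Z[1/p]^{\varrho}\oplus\bigoplus_{\ell\ne p}(\Q_\ell/\Z_\ell)^{\binom{2g}{3}}.$$
In particular, $\CH_1(X)/n\simeq(\Z/n)^{\varrho}$ for every integer $n$ prime to $p$.
\end{coralpha}

The second concerns the Griffiths group $\Griff_1(X)$ of homologically trivial one-cycles modulo algebraic equivalence. We write $\operatorname{N}^\bullet$ for the coniveau filtration.

\begin{coralpha}\label{C:Griffiths}
Let $X$ be an abelian variety of dimension $g\geq 2$ over $\overline\F_p$. Then
$$\Griff_1(X)[1/p]\simeq\bigoplus_{\ell\ne p}(\Q_\ell/\Z_\ell)^{r_\ell},\qquad r_\ell:=\dim H^{2g-3}(X,\Q_\ell)/\operatorname{N}^{g-2}H^{2g-3}(X,\Q_\ell).$$
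If $X$ is ordinary and $g\ge3$, then $r_\ell>0$ for all $\ell\neq p$.
\end{coralpha}

\subsection*{Conventions}
From now on $k=\overline\F_p$ and $\ell\ne p$. We fix an embedding of the Witt ring of $k$ into $\mathbb C$. It trivializes $\Z_\ell(1)$ over $k$, and we show Tate twists only when Galois actions matter. For $V$ smooth and projective of dimension $d$ we put
$$H_i(V):=H^{2d-i}(V,\Z_\ell(d)),\qquad \CH_1(V)_\ell:=\CH_1(V)\otimes\Z_\ell,\qquad \cT(V):=\CH_1(V)[\ell^\infty],$$
and we write $\lambda$ for $\lambda^{d-1}$. Thus $\cT(V)$ is the torsion submodule of $\CH_1(V)_\ell$. Cycles and correspondences have coefficients in $\Z_\ell$, and a homology class is \emph{algebraic} if it is the class of such a cycle.

We use three standard facts without further comment.
\begin{itemize}
\item Algebraically trivial cycles over $k$ form a divisible torsion group.
\item On a surface, a class in $H_2$ that has a nonzero algebraic multiple is algebraic, by the Kummer sequence.
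\item On an abelian variety over $k$, numerically trivial one-cycles are torsion \cite{Soule,Kunnemann}.
\end{itemize}

\section{Divisors on quotients of squares of curves}\label{S:divisors}

\subsection{A family of surfaces}\label{SS:family}
Let $X\neq0$ be an abelian variety with dual $\widehat X$, and put $Y:=X\times\widehat X$. Throughout this section we fix
\begin{itemize}
\item an isogeny $\pi:\widetilde X\to X$ whose kernel $G$ is a non-trivial $\ell$-group;
\item a power $M$ of $\ell$ that is divisible by $|G|$;
\item a cycle $y\in\CH_1(Y)_\ell$.
\end{itemize}

\begin{lem}\label{L:surface}
There exist a smooth projective surface $\Sigma$, a morphism $(f,\hat f):\Sigma\to Y$, and a sum $L$ of three very ample divisors on $\Sigma$, with the following properties.
\begin{enumerate}
\item $(f,\hat f)_*L\equiv y$ modulo $M\CH_1(Y)_\ell$.
\item For every lisse $\ell$-adic or $\ell$-torsion sheaf $\cL$ on $Y$, the map $H^i(Y,\cL)\to H^i(\Sigma,\cL)$ is bijective for $i\le1$.
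\end{enumerate}
\end{lem}

\begin{proof}
Write $y\equiv\sum n_i[B_i]$ modulo $M$, with $n_i\in\Z$ and with $B_i$ integral curves. Embed the normalizations of the $B_i$ disjointly in $\PP^3$. This gives disjoint smooth curves $B_i'\subset Y\times\PP^3$. By \cite{AK}, their union lies on a smooth surface $\Sigma$ cut out by successive smooth ample hypersurfaces. The weak Lefschetz theorem gives (2). Take for $L$ the sum of $\sum n_iB'_i$ and of $M$ times a sufficiently ample divisor.
\end{proof}

Let $U\subset|L|$ be the open set of smooth members $C_t$. By (2) and weak Lefschetz, the map $H_1(C_t)\to H_1(Y)$ is surjective. In particular $C_t$ has genus at least $2$, and the \'etale $G$-cover $Z_t:=C_t\times_X\widetilde X$ is connected. We denote by $\delta:H_1(C_t)\to G$ the homomorphism that classifies this cover, and by $\tilde f:Z_t\to\widetilde X$ the projection. Let $G$ act diagonally on $Z_t\times Z_t$, and put
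$$S_t:=(Z_t\times Z_t)/G,\qquad \nu:S_t\longrightarrow C_t\times C_t.$$
The map $\nu$ is \'etale of degree $|G|$. The difference maps
$$m:C_t\times C_t\to X,\ \ (x,x')\mapsto f(x)-f(x'),\qquad \tilde m:S_t\to\widetilde X,\ \ (z,z')\mapsto\tilde f(z)-\tilde f(z')$$
satisfy $\pi\circ\tilde m=m\circ\nu$.

Let $W_t$ be the kernel of $H_1(Z_t)_{\Q_\ell}\to H_1(C_t)_{\Q_\ell}$. A class $\gamma\in H_2(S_t)_{\Q_\ell}$ pulls back to a correspondence on $Z_t$, and so defines an element $\gamma^\circ\in\End_G(W_t)$. The K\"unneth formula gives an isomorphism
\begin{equation}\label{E:split}
H_2(S_t)_{\Q_\ell}\xrightarrow{\ \sim\ }H_2(C_t\times C_t)_{\Q_\ell}\oplus\End_G(W_t),\qquad\gamma\mapsto(\nu_*\gamma,\gamma^\circ),
\end{equation}
which is compatible with parallel transport along paths in $U$. We fix $t_0\in U(k)$ and drop the subscript $t_0$ from the notation.

\subsection{The monodromy group}
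Let $\Pi$ be the image of $\pi_1(U,t_0)$ in $\operatorname{GL}(W)$. We write $x\mapsto x^*$ for the adjoint with respect to the intersection form. We have $W\otimes\overline\Q_\ell=\bigoplus_{\chi\ne1}W_\chi$, where $\chi$ runs through the non-trivial characters of $G$. Each $W_\chi$ has dimension $2g(C)-2\geq2$ and is dual to $W_{\chi^{-1}}$.

\begin{pro}\label{P:monodromy}
The Lie algebra of $\Pi$ consists of all $x\in\End_G(W)$ that satisfy $x^*=-x$ and have trace zero on every $W_\chi$.
\end{pro}

\begin{proof}
We first show, by Katz's method of moments, that the $W_\chi$ are irreducible and pairwise non-isomorphic. Let $n=\dim|L|$. Choose a finite field over which all the data, including the action of $G$, are defined, and let $\F_q$ run through its finite extensions. Let $\cL_\chi$ be the rank one sheaf attached to $\chi$, and view its trace function $x\mapsto\chi(x)$ on $\Sigma(\F_q)$ as complex-valued. Put
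$$s_\chi:=\sum_{x\in\Sigma(\F_q)}\chi(x),\qquad\tau_\chi(t):=\sum_{x\in C_t(\F_q)}\chi(x)\quad\text{for } t\in|L|(\F_q).$$
For $\chi\ne1$ we have $H^*(Y,\cL_\chi)=0$. By Lemma~\ref{L:surface}(2) and duality, $H^*(\Sigma,\cL_\chi)$ is then concentrated in degree $2$, so $s_\chi=O(q)$ by \cite{Deligne}. Counting the members of $|L|$ through one point and through two points gives
$$\sum_{t}\tau_\chi(t)\overline{\tau_\psi(t)}=\#\PP^{n-2}(\F_q)\,s_\chi\overline{s_\psi}+q^{n-1}s_{\chi\psi^{-1}}.$$
It follows that
$$\sum_{t\in U(\F_q)}\Big|\sum_{\chi\ne1}\tau_\chi(t)\Big|^2\le\big(|G|-1+o(1)\big)\,q^{n+1}.$$
Up to sign, the inner sum is the trace function of the dual of the local system $W$, which is pure of weight one. By \cite[3.3.1 and 3.4.1]{Deligne} and the trace formula, $W$ is a semisimple $\Pi$-module, and the upper limit of the left side divided by $q^{n+1}$ is $\dim\End_\Pi(W)$. So this dimension is at most $|G|-1$, which is the number of summands $W_\chi$. This proves the claim.

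Since $L$ is a sum of three very ample divisors, the singular members of $|L|$ have exactly one node, outside a subset of codimension $2$ in $|L|$. The $G$-cover of such a member has a single orbit of nodes. By the Picard--Lefschetz formula, the local monodromy around the discriminant is unipotent, and acts on each $W_\chi$ by the identity or by transvections. By purity and the simple connectedness of $|L|$, the conjugates of these local monodromy groups generate $\Pi$ topologically. The Zariski closure of $\Pi$ is thus reductive and generated by unipotent elements, so it is connected and semisimple. Therefore $\Pi$ has the same Lie algebra $\mathfrak h$ as its Zariski closure.

An irreducible semisimple linear Lie algebra that is normalized by a transvection is $\mathfrak{sl}$ or $\mathfrak{sp}$ \cite[Thm.~1.4]{Katz}. Hence $\mathfrak h\otimes\overline\Q_\ell$ acts on each $W_\chi$ through a single simple factor, of which $W_\chi$ is the standard representation. If $W_\chi$ and $W_\psi$ belong to the same factor, then they are isomorphic or dual, because they have the same dimension. In that case $\psi=\chi^{\pm1}$. If $\chi^2\ne1$, then $W_\chi$ is not self-dual, so the factor is $\mathfrak{sl}(W_\chi)$. If $\chi^2=1$, the factor preserves the intersection form on $W_\chi$, so it is $\mathfrak{sp}(W_\chi)$. The product of these factors is the Lie algebra in the statement.
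\end{proof}

\subsection{Approximating classes by divisors}
We call a class $\gamma\in H_2(S)$ \emph{admissible} if $\gamma^\circ$ lies in the $\ell$-adic closure $\mathcal A$ of the set
$$\{P(\mu):\ \mu\in\Pi,\ P\text{ a polynomial with coefficients in }\Q_\ell\}\subset\End_G(W).$$
The set $\mathcal A$ is stable under multiplication by scalars.

\begin{pro}\label{P:approx}
Let $\beta_t\in H_2(C_t\times C_t)$, for $t\in U(k)$, be a family of algebraic classes that is invariant under parallel transport. Suppose that there is an admissible class $\gamma\in H_2(S)$ with $\nu_*\gamma\equiv\beta_{t_0}$ modulo $|G|$. Then there are a point $t\in U(k)$ and a divisor $D\in\Pic(S_t)\otimes\Z_\ell$ with $\nu_*[D]=\beta_t$.

If $\nu_*\gamma=\beta_{t_0}$, then one can also arrange that $[D]$ is congruent modulo $M$ to a parallel transport of $\gamma$.
\end{pro}

\begin{proof}
Adding a class $\nu^*\eta$ to $\gamma$ leaves $\gamma^\circ$ unchanged and adds $|G|\eta$ to $\nu_*\gamma$. So we may assume that $\nu_*\gamma=\beta_{t_0}$. Choose $P$ and $\mu$ with $P(\mu)$ close to $\gamma^\circ$.

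Descend the family to a finite field, as above. For $t\in U(k)$, let $\phi_t$ be the Frobenius endomorphism of $Z_t$ relative to the field of definition of $t$. It commutes with $G$. By the Chebotarev density theorem, $\mu$ is a limit of elements $\tau^{-1}\phi_t\tau$, where $\tau$ is the parallel transport along a path from $t_0$ to $t$. Thus the class $\gamma'$ that corresponds under \eqref{E:split} to the pair
$$\big(\beta_{t_0},\ P(\tau^{-1}\phi_t\tau)\big)$$
can be made as close to $\gamma$ as we wish. In particular, we can arrange that $\gamma'$ is the image of a class $\gamma+M\eta$ with $\eta\in H_2(S)$.

The transport $\tau\gamma'$ corresponds to $(\beta_t,P(\phi_t))$. It is a $\Q_\ell$-linear combination of divisor classes, because $\beta_t$ is algebraic and the projector onto $W_t$ lies in $\Q[G]$. Hence the integral class $\tau(\gamma+M\eta)$ is algebraic.
\end{proof}

\subsection{A supply of admissible classes}\label{SS:topology}
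Lift the curve $C$ to the Witt ring of $k$. The cover $Z$ lifts as well. By smooth proper base change, we may identify the homology of $C$, $Z$ and $S$ with the singular homology, with coefficients in $\Z_\ell$, of their lifts to $\mathbb C$. This allows us to describe classes by loops and continuous maps.

By a \emph{system of handles} on $C$ we mean a family of pairs $(a_i,b_i)$ of oriented simple closed curves such that $a_i$ meets $b_i$ transversally in one point, with $\langle a_i,b_i\rangle=1$, and such that different pairs are disjoint. Every family of pairs in $H_1(C)/M$ with these intersection numbers is represented by a system of handles. Indeed, it extends to a symplectic basis, the map $\operatorname{Sp}(\Z)\to\operatorname{Sp}(\Z/M)$ is onto, and every integral symplectic basis is represented by a system of handles.

Two loops $b,a$ in $Z$ give a torus $b\times a\to S$. We denote its class by $[b,a]\in H_2(S)$ and extend the notation bilinearly. We orient the torus so that
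$$[b,a]^\circ(x)=\sum_{\sigma\in G}\langle x,\sigma b\rangle\,\sigma a.$$
Then $\nu_*[b,a]$ lies in $H_1(C)\otimes H_1(C)$. It acts on $H_1(C)$ by $x\mapsto\langle x,\bar b\rangle\bar a$, where the bar denotes the image in $C$.

\begin{lem}\label{L:admissible}
Let $(a_i,b_i)_{i\in I}$ be a system of handles on which $\delta$ vanishes. For each $i$, choose lifts $\tilde a_i,\tilde b_i$ to $Z$ that meet. Let $I'\subset I$ and $\epsilon\in\Z_\ell$. For $i\in I'$, let $c_i$ lie in the $\Z_\ell[G]$-span of the $\tilde b_j$ with $j\in I\smallsetminus I'$. Then the class
$$\gamma=\sum_{i\in I'}[\tilde b_i,\ c_i+\epsilon\tilde a_i]$$
is admissible.
\end{lem}

\begin{proof}
As $\mathcal A$ is closed, we may assume $\epsilon\ne0$. The pairs $(\sigma\tilde a_i,\sigma\tilde b_i)$, for $\sigma\in G$ and $i\in I$, form a system of handles on $Z$. Put $w_i=c_i+\epsilon\tilde a_i$. For $i\in I'$, the vectors $\sigma w_i$ span a totally isotropic subspace, and so do the vectors $\sigma\tilde b_i$. The matrix of pairings between these two families is $\epsilon$ times the identity. Hence $e:=\epsilon^{-1}\gamma^\circ$ satisfies
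$$e^2=e,\qquad ee^*=e^*e=0.$$
The rank of $e^*$ on $W_\chi$ is the rank of $e$ on $W_{\chi^{-1}}$. This equals the rank of $e$ on $W_\chi$, because $\chi$ and $\chi^{-1}$ have $\ell$-power order and so are conjugate over $\Q_\ell$. By Proposition~\ref{P:monodromy}, $e-e^*$ lies in the Lie algebra of $\Pi$. So $\mu=\exp(\ell^n(e-e^*))$ lies in $\Pi$ for large $n$. The idempotent $e$ is a spectral projector of $\mu$, and is therefore a polynomial in $\mu$.
\end{proof}

\section{The image of the Bloch map}\label{S:image}

\subsection{The minimal Poincar\'e class}\label{SS:theta}
Let $X$ be an abelian variety of dimension $g\ge1$, and put $H:=H_1(X)$. Let $\cP$ be the first Chern class of the normalized Poincar\'e bundle on $Y=X\times\widehat X$. It defines a perfect pairing between $H$ and $H_1(\widehat X)$. A cycle $y\in\CH_1(Y)_\ell$ gives a self-correspondence of $X$,
$$\rho_y:=\pr_{12*}\big((X\times y)\cdot\pr_{13}^*\cP\big),$$
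where the intersection is taken on $X\times X\times\widehat X$. The action of $\rho_y$ on $H$ depends only on the K\"unneth component of $[y]$ in $H\otimes H_1(\widehat X)\simeq\End(H)$. We denote by
$$\theta_X\in H\otimes H_1(\widehat X)\subset H_2(Y)$$
the class for which this action is the identity. It equals $\pm\cP^{2g-1}/(2g-1)!$, so it has a nonzero algebraic multiple.

In the setting of \S\ref{SS:family}, let $s:H\to H_1(C_t)$ be the action of the divisor $(1\times\hat f)^*\cP$ on $X\times C_t$. Up to sign, $s$ is the adjoint of $\hat f_*$. The composite $f_*s$ is the action of $\rho_{[C_t]}$. Suppose that $[y]=N\theta_X$ for some integer $N$. Since $\theta_X$ projects to zero in $H_2(X)$ and in $H_2(\widehat X)$, we find that
\begin{equation}\label{E:s}
f_*s\equiv N\ \text{ modulo }M,\qquad s(H)\text{ and }f^*H^1(X)\text{ are totally isotropic modulo }M.
\end{equation}

Now let $N>1$ be a power of $\ell$ such that $N\theta_X$ is algebraic. For the rest of this section we apply \S\ref{S:divisors} with
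\begin{equation}\label{E:data}
\pi=[N]:X\to X,\qquad [y]=N\theta_X,\qquad M\text{ divisible by }N^3|G|.
\end{equation}
Then $G=H/NH$, and $\delta$ is the reduction of $f_*$ modulo $N$.

\begin{lem}\label{L:handles}
Let $h_1,\dots,h_{2g}$ be a basis of $H$. There is a system of handles $(a_i,b_i)_{1\le i\le 2g}$ on $C$, on which $\delta$ vanishes, such that $b_i\equiv s(h_i)$ modulo $M$.
\end{lem}

\begin{proof}
The map $H_1(C)\to H\oplus H_1(\widehat X)$ is onto. So there are $x_i\in\ker f_*$ such that the matrix $\langle x_i,s(h_j)\rangle$ is the identity. Put $x_i'=x_i+\sum_{j<i}\langle x_i,x_j\rangle s(h_j)$. By \eqref{E:s}, the pairs $(x_i',s(h_i))$ have the intersection numbers of a system of handles modulo $M$, and they are killed by $\delta$.
\end{proof}

The following statement will be needed in \S\ref{S:lifting}. The class $\theta_A$ was studied by Beckmann and de Gaay Fortman \cite{BdGF}. Over $k$, its algebraicity is a consequence of the Tate conjecture for surfaces, by \cite{Schoen98}. Over $\mathbb C$ it fails in general \cite{EGFS}.

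\begin{pro}\label{P:theta}
For every abelian variety $A$ over $k$, the class $\theta_A$ is algebraic.
\end{pro}

\begin{proof}
Take $X=A\times\widehat A$, of dimension $g$. Choose bases $h_1,\dots,h_g$ of $H_1(A)$ and $h_{g+1},\dots,h_{2g}$ of $H_1(\widehat A)$ such that $\theta_A=\sum_{i\le g}h_i\otimes h_{g+i}$. Consider the classes
$$\beta_t:=(s\otimes s)(\theta_A)\in H_2(C_t\times C_t).$$
They are invariant under parallel transport. They are algebraic, because a nonzero multiple of $\theta_A$ is algebraic and $s$ is induced by a correspondence.

With the handles of Lemma~\ref{L:handles}, the class $\gamma=\sum_{i\le g}[\tilde b_i,\tilde b_{g+i}]$ is admissible by Lemma~\ref{L:admissible}. It satisfies $\nu_*\gamma\equiv\pm\beta_{t_0}$ modulo $M$. Proposition~\ref{P:approx} gives a divisor $D$ on some $S_t$ with $\nu_*[D]=\beta_t$. By \eqref{E:s} we have, in $H_2(X)$,
$$N^2\,\tilde m_*[D]=m_*\beta_t\equiv-N^2\theta_A\quad\text{modulo }M.$$
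So $\theta_A$ is congruent to an algebraic class modulo $M/N^2$. The algebraic classes form a closed submodule of $H_2(X)$, and $M$ can be taken arbitrarily large.
\end{proof}

\subsection{Surjectivity of the Bloch map}
We keep the data \eqref{E:data}, with $X$ arbitrary. Let $I\subset H_3(X)$ be the saturation of $m_*H_3(C_t\times C_t)$. It does not depend on $t$. It contains $\tilde m_*H_3(S_t)$, because $[N]\circ\tilde m=m\circ\nu$ and $[N]$ acts on $H_3(X)$ by $N^3$. Put $\Lambda:=H_3(X)/I$.

Let $H_3(X,S_t)$ and $H_3(X,C_t\times C_t)$ be the relative homology groups of the maps $\tilde m$ and $m$, defined by mapping cones. The pair $([N],\nu)$ induces a map from the first group to the second. Let $\gamma\in H_2(S_t)$ satisfy $\nu_*\gamma=0$. Then $\tilde m_*\gamma=0$, so $\gamma$ lifts to some $\tilde\gamma\in H_3(X,S_t)$. The image of $\tilde\gamma$ in $H_3(X,C_t\times C_t)$ has zero boundary, and so defines an element $\kappa(\tilde\gamma)\in\Lambda$. Changing the lift by $\xi\in H_3(X)$ changes this element by $N^3\xi$. We obtain a homomorphism
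$$\kappa:\ker\big(\nu_*:H_2(S_t)\to H_2(C_t\times C_t)\big)\longrightarrow\Lambda/N^3\Lambda.$$
All the groups involved form lisse sheaves on $U$, so $\kappa$ is invariant under parallel transport.

\begin{lem}\label{L:kappa}
Let $D$ be a divisor on $S_t$ with $\nu_*[D]=0$. Then $\tilde m_*D\in\cT(X)$, and the image of $\lambda(\tilde m_*D)$ in $\Lambda\otimes\Q_\ell/\Z_\ell$ is $\pm N^{-3}\kappa([D])$.
\end{lem}

\begin{proof}
The cycle $z=\tilde m_*D$ is homologically trivial, hence torsion. We work over a sufficiently large finite field $\F_q$, and we use two standard descriptions of the $\ell$-adic Abel--Jacobi class of $z$ in $H^1(\F_q,H_3(X)(-1))$. Up to sign, it is the image of $\lambda(z)$ under the Bockstein map \cite[\S1]{CTSS}. It is also the class of the extension given by the homology of $X$ relative to the support of $z$ \cite[Lem.~9.4]{Jannsen}.

By the second description, its image in $H^1(\F_q,\Lambda(-1))$ is the class of the cocycle $\varphi\mapsto(\varphi-1)\tilde\gamma$, where $\tilde\gamma\in H_3(X,S_t)(-1)$ lifts $[D]$. The map $\tilde\gamma\mapsto\kappa(\tilde\gamma)$ is Galois-equivariant and is multiplication by $N^3$ on $H_3(X)$. So this cocycle equals $\varphi\mapsto(\varphi-1)N^{-3}\kappa(\tilde\gamma)$. Thus $\lambda(z)$ and $\pm N^{-3}\kappa([D])$ have the same image under the Bockstein map of $\Lambda(-1)$. That map is injective, because $\Lambda(-1)$ has weight $-1$.
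\end{proof}

\begin{pro}\label{P:surjective}
For every abelian variety $X$ over $k$, the map $\lambda:\cT(X)\to H_3(X)\otimes\Q_\ell/\Z_\ell$ is surjective.
\end{pro}

\begin{proof}
Take the handles of Lemma~\ref{L:handles}. Fix $i\ne j$ and $h\in H$. Choose a loop $c$ on $C$ with $f_*c\equiv h$ modulo $N$, and put $\sigma=\delta(c)$. The class
$$\gamma:=[\tilde b_i,\sigma\tilde b_j]-[\tilde b_i,\tilde b_j]$$
is admissible by Lemma~\ref{L:admissible}, and $\nu_*\gamma=0$. We claim that
\begin{equation}\label{E:kappa}
\kappa(\gamma)=\pm N^2\,h_i\wedge h_j\wedge h,
\end{equation}
where we identify $H_3(X)$ with $\bigwedge^3H$.

Let $J$ be the Jacobian of $C$, and let $\widetilde J\to J$ be the pull-back of $[N]$ along the homomorphism $J\to X$ induced by $f$. The maps $m$ and $\tilde m$ factor through $C\times C\to J$ and $S\to\widetilde J$. The latter two maps lift to $\mathbb C$ together with $C$, so we may compute with singular chains. In $\widetilde J$, the two tori that define $\gamma$ differ by the translation by $\pm\sigma$. Translate one of them along a path in $\widetilde J$ that lifts $\pm c$. This sweeps out a $3$-chain whose boundary is their difference, and so gives a lift $\tilde\gamma$. The image of the chain in $J$ is a $3$-cycle of class $\pm b_i\wedge b_j\wedge c$. Since $f_*b_i\equiv Nh_i$ and $f_*b_j\equiv Nh_j$ modulo $M$, this proves \eqref{E:kappa}.

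Apply Proposition~\ref{P:approx} with $\beta_t=0$. We get a divisor $D$ with $\nu_*[D]=0$ and $\kappa([D])=\kappa(\gamma)$. By Lemma~\ref{L:kappa}, the image of $\lambda$ in $\Lambda\otimes\Q_\ell/\Z_\ell$ contains $N^{-1}h_i\wedge h_j\wedge h$. These elements generate the $N$-torsion, and $N$ can be taken arbitrarily large. So $\lambda$ maps onto $\Lambda\otimes\Q_\ell/\Z_\ell$. Its image also contains $I\otimes\Q_\ell/\Z_\ell$, by Theorem~\ref{T:known} for divisors on $C\times C$.
\end{proof}

\section{Lifting one-cycles along isogenies}\label{S:lifting}

\subsection{Isogenies of prime degree}
For each abelian variety $X$, use Proposition~\ref{P:theta} to choose a cycle $R_X\in\CH_1(X\times\widehat X)_\ell$ of class $\theta_X$, and put $\rho:=\rho_{R_X}$. The correspondence $\rho$ acts as the identity on $H_1(X)$. Since the Poincar\'e bundle is algebraically trivial on the fibers of both projections, $\rho$ has degree zero over the first factor, and $\rho_*$ kills $\CH_1(X)_\ell$. We define a second self-correspondence of $X$ by
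$$E:=d\circ(1\otimes\rho)\circ\Delta,$$
where $\Delta:X\to X\times X$ is the diagonal and $d(x,x')=x-x'$. We use the same letters $\rho$ and $E$ for all abelian varieties.

\begin{pro}\label{P:lift}
Let $X_1$ and $X_2$ be abelian varieties, and let $\pi:\widetilde X_1\to X_1$ be an isogeny of degree $\ell$. For every $z\in\cT(X_1\times X_2)$, both cycles
$$z+(E\otimes1)_*z\qquad\text{and}\qquad(1\otimes E)_*z$$
lie in $(\pi\times1)_*\cT(\widetilde X_1\times X_2)$.
\end{pro}

\begin{proof}
Put $X=X_1\times X_2$ and $\widetilde X=\widetilde X_1\times X_2$, and write $\pi$ also for $\pi\times1$. Fix $n\in\{0,1\}$ and let $\alpha=1\times[n]\in\End(X)$. Then $1-\alpha=\pi\circ\alpha'$ for some homomorphism $\alpha':X\to\widetilde X$. For $y\in\CH_1(Y)_\ell$ define
$$\Psi(y):=\pr_{X*}y+d_{\alpha*}\big((y\times y)\cdot\pr_{14}^*\cP\big)\in\CH_1(X)_\ell.$$
Here the intersection is taken on $Y\times Y=X\times\widehat X\times X\times\widehat X$, and $d_\alpha(x,\xi,x',\xi')=x-\alpha x'$. We claim that
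\begin{equation}\label{E:claim}
\Psi(y)\in\pi_*\CH_1(\widetilde X)_\ell\qquad\text{whenever }[y]=\theta_X.
\end{equation}

To prove this, apply \S\ref{S:divisors} to $\pi$, $y$ and $M=\ell$. Choose a basis $h_0,\dots,h_{2g-1}$ of $H$ such that $h_0$ maps to a generator of $G=H/\pi_*H_1(\widetilde X)$ and the other $h_i$ map to zero. Let $(h_i^*)$ be the dual basis. By \eqref{E:s} with $N=1$, there is a system of handles $(a_i,b_i)_{0\le i<2g}$ on $C$ such that, modulo $\ell$,
$$a_i\equiv s(h_i),\qquad\langle x,b_i\rangle\equiv h_i^*(f_*x)\quad\text{for all }x\in H_1(C).$$
Then $\delta(x)=\langle x,b_0\rangle\,\delta(a_0)$, and $\delta$ vanishes on the handles with $i\geq1$.

Let $\varepsilon:C\to a_0\subset C$ be a continuous map to the circle $a_0$ that induces $x\mapsto\langle x,b_0\rangle a_0$ on $H_1$. It has degree zero and preserves $\delta$, so it lifts to a $G$-equivariant map $\tilde\varepsilon:Z\to Z$. The quotient by $G$ of the graph of $\tilde\varepsilon$ defines a class $\gamma_0\in H_2(S)$, and $\nu_*\gamma_0$ is the class of the graph of $\varepsilon$. The map $\tilde\varepsilon$ factors through the preimage of $a_0$. This preimage is a single circle, on whose homology $G$ acts trivially. Hence $\gamma_0^\circ=0$. By Lemma~\ref{L:admissible}, the class
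$$\gamma:=\gamma_0+\sum_{i\ge1}[\tilde b_i,\tilde a_i]$$
is admissible. The class $\nu_*\gamma$ is the sum of $[C\times\mathrm{pt}]$ and of the element of $H_1(C)\otimes H_1(C)$ that acts by $x\mapsto\sum_{i\geq0}\langle x,b_i\rangle a_i$. This endomorphism is congruent to $sf_*$ modulo $\ell$. So $\nu_*\gamma$ is congruent modulo $\ell$ to the class of $B_{t_0}$, where
$$B_t:=C_t\times\mathrm{pt}+(f\times\hat f)^*\cP\in\Pic(C_t\times C_t).$$

By Proposition~\ref{P:approx}, for some $t$ the divisor $B_t$ is algebraically equivalent to a divisor $\nu_*D$. Consider the map $m_\alpha:C_t\times C_t\to X$ given by $m_\alpha(x,x')=f(x)-\alpha f(x')$. The composite $m_\alpha\circ\nu$ factors through $\pi$, by way of the map $\tilde m+\alpha'\circ f\circ\pr_2\circ\nu$. On the other hand, $m_{\alpha*}B_t$ is algebraically equivalent to $\Psi([C_t])$, and $[C_t]\equiv y$ modulo $\ell$. Since $\pi_*\pi^*=\ell$, the image of $\pi_*$ contains all multiples of $\ell$, and in particular all algebraically trivial cycles. This proves \eqref{E:claim}.

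Now let $R=R_{X_1}+R_{X_2}$, each term being embedded in $Y$ along the corresponding factor. Its class is $\theta_X$. View $z$ as a cycle on $X\times\{0\}\subset Y$. Then $R+z$ also has class $\theta_X$. As $\cP$ is trivial on $X\times\{0\}$, we get
\begin{align*}
\Psi(R+z)-\Psi(R)&=z+d_{\alpha*}\big((z\times R)\cdot\pr_{14}^*\cP\big)\\
&=z+(E\otimes1)_*z+n\,(1\otimes E)_*z.
\end{align*}
For $n=0$, the second equality uses that $\rho$ has degree zero. By \eqref{E:claim}, this torsion cycle equals $\pi_*w$ for some cycle $w$. The cycle $w$ is torsion, because $\pi^*\pi_*w$ is algebraically equivalent to $\ell w$. The cases $n=0$ and $n=1$ together give the proposition.
\end{proof}

\subsection{Modified diagonals}\label{SS:diagonals}
In this subsection $C$ is any smooth projective curve over $k$, with a base point $e$. Consider the projectors
$$\varpi_+:=\Delta_C-C\times e,\qquad\varpi:=\varpi_+-e\times C.$$
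Let $\Delta_n\subset C^n$ be the small diagonal. The modified diagonals of Gross and Schoen \cite{GS} are the cycles
$$\Gamma_n:=(\varpi_+^{\otimes n})_*\Delta_n\in\CH_1(C^n)_\ell.$$
Since $\varpi_{+*}[e]=0$, we have $\Gamma_3=(\varpi^{\otimes3})_*\Gamma_3$. In particular $\Gamma_3$ is homologically trivial.

Let $\iota:C\to J$ be the Abel--Jacobi map based at $e$. Let $u$ be the correspondence from $J$ to $C$ given by the normalized universal line bundle of degree zero. Then
\begin{equation}\label{E:u}
u\circ\iota=\varpi,\qquad\varpi\circ u=u,\qquad u\circ(\phi+\psi)=u\circ\phi+u\circ\psi
\end{equation}
for any two morphisms $\phi,\psi$ from a smooth projective variety to $J$.

\begin{pro}\label{P:diagonals}
The cycle $\Gamma_3$ is torsion and is divisible by every power of $\ell$. Moreover, $\Gamma_4=0$ in $\CH_1(C^4)_\ell$.
\end{pro}

\begin{proof}
On $J$, the additivity in \eqref{E:u} and the fact that $\rho$ has degree zero give $u\circ E=-u\circ\rho$. The divisors $u\circ\rho$ and $u$ on $J\times C$ act in the same way on $H_1(J)$, and both act as zero on $H_0(J)$ and $H_2(J)$. So they are algebraically equivalent, and $u\circ E\equiv-u$ modulo $\ell$.

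For an abelian variety $A$, put $P(A):=(1\otimes\varpi)_*\cT(A\times C)$. Let $\pi:\widetilde A\to A$ be an isogeny of degree $\ell$, and let $w\in P(A)$. Apply the second assertion of Proposition~\ref{P:lift} to $(1\times\iota)_*w\in\cT(A\times J)$, and then apply $1\otimes u$. We find that
$$P(A)\subset(\pi\times1)_*P(\widetilde A)+\ell\CH_1(A\times C)_\ell.$$
By induction, the same holds for every isogeny $\pi$ of $\ell$-power degree.

Now take $A=J\times J$ and $\pi=[\ell]\times1$. For $v\in(\varpi^{\otimes3})_*\cT(C^3)$, we have $(\iota\times\iota\times1)_*v\in P(A)$. The correspondence $u\otimes u\otimes1$ maps this cycle back to $v$. It also maps the image of $(\pi\times1)_*$ into the multiples of $\ell$, because $u\circ[\ell]=\ell u$. So $v$ is divisible by $\ell$. It follows that the group $(\varpi^{\otimes3})_*\cT(C^3)$ is divisible. This group contains $\Gamma_3$: the image of $\Gamma_3$ in $J^3$ is homologically trivial, hence torsion, and $u^{\otimes3}$ maps it back to $\Gamma_3$.

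For the last statement, view $\partial:=(1\otimes\varpi_+\otimes\varpi_+)_*\Delta_3$ as a correspondence from $C$ to $C^2$. Since $\partial_*[e]=0$, we have $(\partial\otimes1\otimes1)_*\Gamma_3=\Gamma_4$. Now $\partial=\Gamma_3+e\times\Gamma_2$, and the second term composes to zero with $\varpi$. Therefore
$$\Gamma_4=(\Gamma_3\otimes1\otimes1)_*\Gamma_3.$$
The right side is bilinear in the two copies of $\Gamma_3$. One copy is torsion and the other is divisible by every power of $\ell$, so it vanishes.
\end{proof}

For a homomorphism $\phi$ of abelian varieties, the push-forward $\phi_*$ is not additive in $\phi$. The proposition bounds this failure.

\begin{lem}\label{L:polynomial}
Let $X$ and $X'$ be abelian varieties over $k$, and let $z\in\CH_1(X)_\ell$.
\begin{enumerate}
\item $\sum_{n=0}^4(-1)^n\binom4n[n]_*z=0$.
\item For all homomorphisms $\phi,\psi:X\to X'$, we have $(\phi+\ell^2\psi)_*z\equiv\phi_*z$ modulo $\ell$.
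\end{enumerate}
\end{lem}

\begin{proof}
As in Lemma~\ref{L:surface}, the cycle $z$ is the image of a divisor on a smooth projective surface mapping to $X$, and we may assume that the surface has a point over the origin. Every divisor on the surface is linearly equivalent to a difference of smooth curves through that point. So we may assume that $z=j_*[C]$ for a morphism $j:C\to X$ with $j(e)=0$.

For homomorphisms $\phi_1,\dots,\phi_r:X\to X'$, the alternating sum
$$\sum_{K\subset\{1,\dots,r\}}(-1)^{r-|K|}\Big(\sum_{i\in K}\phi_i\Big)_*z$$
is the image of $\Gamma_r$ under the map $(x_i)\mapsto\sum\phi_ij(x_i)$. The case $r=4$ of Proposition~\ref{P:diagonals} gives (1). The case $r=3$ shows that the map $\Phi:\phi\mapsto\phi_*z$, with values in $\CH_1(X')/\ell$, is quadratic. This means that $b(\phi,\psi):=\Phi(\phi+\psi)-\Phi(\phi)-\Phi(\psi)$ is bi-additive. Hence
$$\Phi(\phi+n\psi)=\Phi(\phi)+n\,b(\phi,\psi)+n\,\Phi(\psi)+\tbinom n2b(\psi,\psi),$$
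and $n=\ell^2$ gives (2).
\end{proof}

\subsection{Torsion one-cycles are divisible}

\begin{teo}\label{T:divisible}
For every abelian variety $X$ over $k$, the group $\cT(X)$ is divisible.
\end{teo}

\begin{proof}
Put $\oT(X):=\cT(X)/\ell$. This group embeds in $\CH_1(X)/\ell$, so Lemma~\ref{L:polynomial}(2) applies to it.

We first show that an element of $\oT(X_1\times X_2)$ vanishes if its two projections vanish. Fix $X_2$, and let $K(X_1)$ be the kernel of the projector $(1\times0)_*$ on $\oT(X_1\times X_2)$. It is a direct summand, compatible with all correspondences in the variable $X_1$.

Use the second assertion of Proposition~\ref{P:lift} with the two factors exchanged. For every isogeny $\pi:\widetilde X_2\to X_2$ of degree $\ell$, it gives
$$(E\otimes1)_*\oT(X_1\times X_2)\subset(1\times\pi)_*\oT(X_1\times\widetilde X_2).$$
The operators $E\otimes1$ and $1\times\pi$ commute. Write $[\ell^2]:X_2\to X_2$ as a composite of $r$ isogenies of degree $\ell$. Then
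$$(E\otimes1)^r_*\,\oT(X_1\times X_2)\subset(1\times[\ell^2])_*\oT(X_1\times X_2)=(1\times0)_*\oT(X_1\times X_2).$$
So $E\otimes1$ is nilpotent on $K(X_1)$, and $1+E\otimes1$ is bijective on $K(X_1)$.

The first assertion of Proposition~\ref{P:lift} now shows that $K(\widetilde X_1)\to K(X_1)$ is onto for every isogeny $\widetilde X_1\to X_1$ of degree $\ell$. The same then holds for every isogeny of $\ell$-power degree. Hence
$$K(X_1)=([\ell^2]\times1)_*K(X_1)=(0\times1)_*K(X_1).$$
So the projector $(0\times1)_*$ is the identity on $K(X_1)$, which is what we wanted.

Finally, let $z\in\oT(X)$. The element $((1\otimes\rho)\circ\Delta)_*z$ of $\oT(X\times X)$ has first projection zero, because $\rho$ has degree zero. Its second projection is $\rho_*z=0$. So it vanishes, and therefore $E_*z=0$. By Proposition~\ref{P:lift} with $X_2=0$, every isogeny of degree $\ell$ induces a surjection on $\oT$. Hence so does $[\ell^2]$. But $[\ell^2]_*=0$ on $\oT(X)$, by Lemma~\ref{L:polynomial}(2). Thus $\oT(X)=0$.
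\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{SS:main}
The map $\lambda$ is surjective by Proposition~\ref{P:surjective}. Let $K$ be its kernel. We show that $K$ is divisible and that its Tate module $T_\ell K$ vanishes. Together these give $K=0$.

For the first point we use \cite[Lem.~1.7]{ACMV}: a surjection of abelian groups with $\ell$-divisible source has $\ell$-divisible kernel if and only if it induces a surjection on $\ell$-adic Tate modules. By Theorem~\ref{T:divisible}, it is therefore enough to show that
$$T_\ell\lambda:T_\ell\cT(X)\longrightarrow H_3(X)$$
is onto. Choose a curve $C\to X$ such that $H_1(C)\to H_1(X)$ is onto, and use the notation of \S\ref{SS:diagonals}. Consider the Bloch map
$$(\varpi^{\otimes3})_*\cT(C^3)\longrightarrow H_1(C)^{\otimes3}\otimes\Q_\ell/\Z_\ell.$$
It is surjective, as one sees by applying $u^{\otimes3}$ to Proposition~\ref{P:surjective} for $J^3$. It is injective by Theorem~\ref{T:known}, since one-cycles on $C^3$ have codimension $2$. So it is an isomorphism on Tate modules. The sum map $C^3\to X$ sends $H_1(C)^{\otimes3}$ onto $H_3(X)$. Hence $T_\ell\lambda$ is onto, and $K$ is divisible.

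For the second point, let $z\in T_\ell K$. Correspondences with rational coefficients act on the rational Tate modules of Chow groups. The Fourier transform $\sum_j\cP^j/j!$ is an invertible correspondence from $X$ to $\widehat X$ \cite{Beauville,DM}. So it is enough to prove the vanishing of each
$$z_j:=(\cP^j)_*z\in T_\ell\CH^{j-1}(\widehat X).$$
For $j\le3$, the Bloch map is injective in codimension $j-1$ by Theorem~\ref{T:known}, and it kills $z_j$. So $z_j=0$. For $j\geq4$, we use the identity $\cP^j\circ[n]=n^j\cP^j$. With Lemma~\ref{L:polynomial}(1) it gives
$$\Big(\sum_{n=0}^4(-1)^n\binom4nn^j\Big)z_j=0.$$
The coefficient is the number of surjections from a set with $j$ elements to a set with $4$ elements, so it is nonzero. Tate modules are torsion-free, so $z_j=0$ here too. \qed

\section{Applications to Chow groups and Griffiths groups}\label{S:applications}

\subsection{The structure of the Chow group}

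\begin{proof}[Proof of Corollary~\ref{C:Chow}]
The torsion subgroup of $\CH_1(X)$ is the group of numerically trivial cycles. The quotient by it is therefore free of rank $\varrho$, and splits off as a direct summand. By Theorem~\ref{T:main}, for $\ell\neq p$ the $\ell$-primary torsion is isomorphic to $H_3(X)\otimes\Q_\ell/\Z_\ell$. The module $H_3(X)$ is free of rank $\binom{2g}3$.
\end{proof}

\subsection{The Griffiths group}

\begin{proof}[Proof of Corollary~\ref{C:Griffiths}]
The homologically trivial one-cycles on $X$ are exactly the torsion ones. By \cite[Prop.~5.2]{Suwa}, $\lambda$ maps the algebraically trivial cycles in $\cT(X)$ onto the image of $\operatorname{N}^{g-2}H^{2g-3}(X,\Q_\ell)$ in $H^{2g-3}(X,\Q_\ell/\Z_\ell)$. The first assertion now follows from Theorem~\ref{T:main}.

For the second, work over a large finite field $\F_q$. The eigenvalues of Frobenius on $\operatorname{N}^{g-2}H^{2g-3}(X,\Q_\ell)$ are divisible by $q^{g-2}$. If $X$ is ordinary and $g\ge3$, then $H^{2g-3}(X,\Q_\ell)$ has an eigenvalue of slope $g-3$. Hence $r_\ell>0$.
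\end{proof}

\end{document}
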